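\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{On overlapping local equilibria and the relaxation\\
of Glauber and Kawasaki dynamics\\ in the phase coexistence region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ising model in a cube of side $L$, in dimension $d\ge3$ and at any subcritical temperature. With free boundary conditions, we prove that the $k$-th eigenvalue of the generator is $\exp(-(\Gamma_k+o(1))L^{d-1})$, where $\Gamma_k$ is a min-max value of the surface energy. This holds both for Glauber dynamics and for the conservative Kawasaki dynamics, and it extends to any boundary condition for which the static large deviation principle holds. We identify $\Gamma_1$ as a mountain pass energy in the first case and compute its small-droplet asymptotics in the second. The proof covers the configuration space by overlapping local equilibria and links them by soft capacities, following Bianchi, Gaudillière and Milanesi. The local Poincaré inequalities come from exchanging disagreement clusters between two replicas, which requires no monotonicity of the dynamics.
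\end{abstract}

\section{Model and main results}

This paper determines the exponential rate at which the Ising model in a large box relaxes to equilibrium below the critical temperature. For Glauber dynamics in the plane this rate has been known for thirty years \cite{Mar94,CGMS}. In higher dimension it has been studied under additional assumptions on the equilibrium state \cite{BI}. We treat the whole coexistence region in every dimension $d\ge3$. We also treat Kawasaki dynamics, for which we know of no exact rate at any fixed subcritical temperature.

It helps to begin with the expected picture, in a cube of side $L$ with free boundary conditions.
\begin{itemize}
\item Under Glauber dynamics the system stays for a long time in one of the two pure phases. To reach the other one it has to send an interface across the box.
\item Under Kawasaki dynamics at low density, the minority phase forms a droplet in a corner. To reach equilibrium the system has to carry this droplet to the other corners.
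\item In both cases, an arrangement of the phases with surface energy $F$ has probability about $\exp(-FL^{d-1})$. The relaxation time should be the inverse probability of the worst arrangement met along the best route.
\end{itemize}
One half of this prediction is a bottleneck estimate. The other half raises two questions.
\begin{itemize}
\item[i.] Once the macroscopic arrangement is given, do the microscopic degrees of freedom relax in time $\exp(o(L^{d-1}))$, or can they hide further barriers of surface order?
\item[ii.] If they do relax, how can such local information be turned into a global Poincaré inequality?
\end{itemize}

For the second question we use the main idea of Bianchi, Gaudillière and Milanesi \cite{BGM}. They replace a partition of the configuration space by a cover with \emph{overlapping} sets, ask only for rough bounds on the relaxation inside each set, and compare the sets through soft capacities. This suits our problem because a macroscopic arrangement defines a set of configurations only up to a tolerance. We use one set for each arrangement and bound each soft capacity from below by the mass of an overlap. To answer the first question we take two independent configurations with the same arrangement and exchange their spins progressively. We show that this can be done at a cost $\exp(o(L^{d-1}))$.

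Section~\ref{results} states the results and Section~\ref{history} compares them with earlier work. Section~\ref{basic} contains the estimates that do not involve the surface energy. The three theorems are proved in Sections~\ref{proof1}, \ref{proof2} and~\ref{proof3}.

\subsection{Surface energy and small eigenvalues}\label{results}

Fix $d\ge3$ and $\beta>\beta_c(d)$, and let $m^*>0$ be the spontaneous magnetization. Put
\[
\Lambda=\{1,\dots,L\}^d,\qquad N=L^d,\qquad S=L^{d-1}.
\]
The Ising measure on $\{-1,1\}^\Lambda$ is
\[
\mu(\sigma)\propto\exp\Bigl(\beta\sum_{xy}\sigma_x\sigma_y+\beta\sum_x b_x\sigma_x\Bigr),
\]
where the first sum runs over the nearest-neighbour edges of $\Lambda$. The boundary field satisfies $|b_x|\le d$ and vanishes unless $x$ has a neighbour outside $\Lambda$. Free boundary conditions correspond to $b=0$.

For \emph{Glauber dynamics}, the state space is $\XX=\{-1,1\}^\Lambda$ and a move flips one spin. For \emph{Kawasaki dynamics}, $\XX=\{\sum_x\sigma_x=M_L\}$, where $M_L$ has the parity of $N$ and $M_L/N\to m\in(-m^*,m^*)$, and a move exchanges two opposite neighbouring spins. In both cases the moves have rates $w(\sigma,\sigma')\in[1/w_0,w_0]$ for a constant $w_0$, and they are reversible for $\pi=\mu(\cdot\mid\XX)$. The Dirichlet form is
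\[
\DD(f)=\frac12\sum_{\sigma,\sigma'}\pi(\sigma)w(\sigma,\sigma')\bigl(f(\sigma')-f(\sigma)\bigr)^2,
\]
and $0=\gamma_0<\gamma_1\le\gamma_2\le\cdots$ are its eigenvalues in $\ell^2(\pi)$.

Let $Q=(0,1]^d$. The \emph{profile} of $\sigma$ is the function $u_\sigma(z)=\sigma_{\lceil Lz\rceil}/m^*$ on $Q$. It belongs to
\[
E=\{u\in L^\infty(Q):|u|\le1/m^*\},\qquad\text{with metric}\quad
\rho(u,u')=\sup_B\Bigl|\int_B(u-u')\Bigr|,
\]
where $B$ ranges over boxes with sides parallel to the axes. This metric induces the weak$^*$ topology, so $E$ is compact. On $\pm1$-valued functions the topology is that of $L^1$, since $\|u-u'\|_1=\int u(u-u')$.

\medskip\noindent{\bf Hypotheses $(H)$:} {\it
\begin{itemize}
\item[1.] Under $\mu$ the profile satisfies a large deviation principle on $E$, with speed $S$ and with a lower semicontinuous rate function $F$ that is finite only on $\pm1$-valued functions.
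\item[2.] (For Kawasaki dynamics only.) There is a profile $u$ with $F(u)<\infty$ and $\int u=m/m^*$. Every such $u$ is the limit of two sequences $u_n^+$ and $u_n^-$ with $\int u_n^-<\int u<\int u_n^+$ and $\limsup F(u_n^\pm)\le F(u)$.
\end{itemize}}

These hypotheses concern equilibrium only, and \emph{they hold for free boundary conditions at every $\beta>\beta_c$}. Indeed, let $\tau$ be the surface tension, with the factor $\beta$ included. It is a norm, invariant under the symmetries of the cube. For $A\subset Q$ let
\[
P(A)=\int_{\partial^*A\cap(0,1)^d}\tau(n)\,d\mathcal H^{d-1}
\]
if $A$ has finite perimeter, and $P(A)=\infty$ otherwise. Cerf and Pisztora \cite{CP} proved the first hypothesis for $b=0$, with $F(u)=P(\{u=1\})$ for $\pm1$-valued $u$. They state it for the partition of $Q$ into phases read from local magnetizations, which is exponentially equivalent to the profile in the metric $\rho$. Their two conditions on $\beta$ hold for all $\beta>\beta_c$ by \cite{Bod05,Bod06}. For the second hypothesis, a slab gives existence, and $u_n^\pm$ is obtained by adding or removing a small ball centred at a density point.

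For Glauber dynamics put $J=F$. For Kawasaki dynamics put $J=F-\min\{F(u):\int u=m/m^*\}$ on the set $\{\int u=m/m^*\}$, and $J=\infty$ elsewhere. The communication height between two profiles is
\[
\Phi(u,u')=\inf\bigl\{h: u\text{ and }u'\text{ lie in the same connected component of }\{J\le h\}\bigr\}.
\]
It satisfies $\Phi(u,u'')\le\max(\Phi(u,u'),\Phi(u',u''))$. The $k$-th \emph{critical depth} is
\[
\Gamma_k=\inf_{\substack{V\subset\{J<\infty\}\\1\le|V|\le k}}\ \sup_{u:\,J(u)<\infty}\ \Bigl(\min_{u'\in V}\Phi(u,u')-J(u)\Bigr).
\]

\begin{thm}\label{main}
Assume $(H)$. For Glauber and for Kawasaki dynamics, and for every $k\ge1$, the depth $\Gamma_k$ is finite and
\[
\lim_{L\to\infty}-\frac1{L^{d-1}}\ln\gamma_k=\Gamma_k .
\]
In particular this holds with free boundary conditions for all $d\ge3$ and $\beta>\beta_c$.
\end{thm}

\noindent{\bf Comments:}
\begin{itemize}
\item[i.] The total variation mixing time lies between constant multiples of $1/\gamma_1$ and $N/\gamma_1$. It is therefore $\exp((\Gamma_1+o(1))L^{d-1})$.
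\item[ii.] The large deviation principle of \cite{CP} also covers boundary conditions that are $+$, $-$ or free on each face. The theorem then applies with the corresponding boundary terms in $F$.
\item[iii.] Apart from $(H)$ and monotonicity in the boundary condition at equilibrium, the proof uses one fact about the model. By \cite{DGR}, there is $c>0$ such that the infinite-volume plus state satisfies
\begin{equation}\label{dgr}
0\le\langle\sigma_0\sigma_y\rangle^+-(m^*)^2\le e^{-c|y|}.
\end{equation}
\item[iv.] The theorem gives no prefactor. When $\Gamma_k=0$ it only says that $\gamma_k=\exp(o(L^{d-1}))$.
\end{itemize}

We now evaluate $\Gamma_1$ for free boundary conditions. Write $\tau_0=\tau(e_1)$.

\begin{thm}\label{glauber}
For Glauber dynamics with free boundary conditions, $\Gamma_1$ is the mountain pass energy $\Phi(-1,+1)$ between the two pure phases, and
\[
\tau_0/\sqrt d\le\Gamma_1\le\tau_0 .
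\]
Moreover $\Gamma_1=\tau_0$ if $\tau(n)\ge\tau_0$ for all unit vectors $n$. The same equality holds, with no further condition, for $\beta$ larger than some $\beta_0(d)$.
\end{thm}

\noindent{\bf Comment:} We expect $\Gamma_1=\tau_0$ for all $\beta>\beta_c$, but we do not prove it. What remains is a static question about the anisotropy of $\tau$.

\medskip
Let $\WW=\{z:z\cdot n\le\tau(n)\text{ for all }n\}$ be the Wulff shape. For Kawasaki dynamics let $v=(1+m/m^*)/2$ be the volume fraction of the plus phase.

\begin{thm}\label{kawasaki}
For Kawasaki dynamics with free boundary conditions, at any fixed $\beta>\beta_c$,
\[
\Gamma_1=\bigl(2^{1/d}-1\bigr)\,\frac d2\,|\WW|^{1/d}\,v^{1-1/d}+O(v)\qquad\text{as }v\downarrow0 .
\]
\end{thm}

\noindent{\bf Comment:} The main term is the energy of two corner droplets of volume $v/2$ minus that of one corner droplet of volume $v$. It is the cost of evaporating the droplet and condensing it again in another corner.

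\subsection{The issue of microscopic interfaces}\label{history}

With free boundary conditions and at low temperature, Thomas \cite{Tho} showed that the gap of Glauber dynamics is at most $\exp(-cL^{d-1})$. Surface-order large deviations \cite{Pis,Bod05} extend this to all $\beta>\beta_c$, and canonical paths give a lower bound of the same form with another constant \cite{Mar99}. In the plane, Martinelli \cite{Mar94} identified the constant as $\tau_0$ for large $\beta$. Cesi, Guadagni, Martinelli and Schonmann \cite{CGMS} reached all $\beta>\beta_c$. These proofs move a microscopic interface through the box by block updates, using monotonicity and estimates on contours. Similar tools underlie the planar results in a vanishing field \cite{SS,GMV}, which motivated \cite{BGM}.

The closest work in higher dimension is that of Bodineau and Ioffe \cite{BI}, who extended Martinelli's analysis to $d\ge3$. They localize the interface in Hausdorff distance. To do so they assume strict convexity of the surface tension and a mixing property of the FK measures, which can be checked at low enough temperature. The low-temperature assertion of Theorem~\ref{glauber} falls in the regime they consider, and we prove it only to make the identification of $\Gamma_1$ self-contained. More recently, Gheissari and Sinclair \cite{GS} proved fast relaxation within a phase from suitable initial laws, which is a different question from the cost of changing phase. For Kawasaki dynamics, Cancrini, Cesi and Martinelli \cite{CCM} showed that the planar gap with free boundary conditions is exponentially small in $L$ at low temperature.

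Several of our tools are borrowed. Soft capacities were introduced in \cite{BG} and extended to overlapping sets in \cite{BGM}; see \cite{MR} for an earlier decomposition theorem with overlaps. Critical depths come from the small-noise theory of diffusions \cite{HKS}. Encoding a path by a complementary configuration is due to Jerrum and Sinclair \cite{JS}. The two-replica cluster representation is that of Chayes, Machta and Redner \cite{CMR}, and exchanging its clusters is a case of Sheffield's cluster swapping \cite{She}. The parity argument in Lemma~\ref{path} is the classical solution of the mountain climbing problem \cite{GPY}.

To the best of our knowledge, the following points are new.
\begin{itemize}
\item The exact exponent for Glauber dynamics in $d\ge3$ at every subcritical temperature, with no assumption on the surface tension.
\item The exact exponent for Kawasaki dynamics.
\item The exponents of all the eigenvalues $\gamma_k$, for any boundary condition satisfying $(H)$.
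\item A local Poincaré inequality around an arbitrary profile of finite energy (Proposition~\ref{local}), whose proof never locates an interface.
\end{itemize}

\section{Basic definitions and properties}\label{basic}

The constants $C$ and $c$ do not depend on $L$, and all estimates are meant for $L$ large. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $\ell^2(\pi)$, and $\pi_\RR=\pi(\cdot\mid\RR)$.

\subsection{Hybrid configurations}

Given configurations $\sigma,\xi$ and a set $A\subset\Lambda$, let $(\sigma^A,\xi^A)$ be the pair obtained by exchanging their values on $A$. Suppose that at most $j$ edges join $A$ to its complement and have $\sigma\ne\xi$ at both ends. The other terms of the total energy are unchanged by the exchange, so
\begin{equation}\label{cut}
\mu(\sigma)\mu(\xi)\le e^{4\beta j}\mu(\sigma^A)\mu(\xi^A).
\end{equation}
If $\sigma$, $\xi$ and $\sigma^A$ are in $\XX$, then so is $\xi^A$.

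Let $|\nabla f|^2(\sigma)=\sum_{\sigma'}(f(\sigma')-f(\sigma))^2$. Here $\sigma'\in\XX$ differs from $\sigma$ at one site for Glauber dynamics, and at two \emph{arbitrary} sites for Kawasaki dynamics.

\begin{lmm}\label{grad}
We have $\pi(|\nabla f|^2)\le L^C\DD(f)$.
\end{lmm}

\begin{proof}
Only the Kawasaki case needs an argument. Let $\sigma_x=1$ and $\sigma_y=-1$, and fix a shortest lattice path from $x$ to $y$. Let $x=x_1,\dots,x_j$ be its plus sites, in order. Walk the plus spin at $x_j$ to $y$, then the one at $x_{j-1}$ to $x_j$, and so on. This exchanges $\sigma_x$ and $\sigma_y$ in at most $dL$ moves. Each intermediate configuration differs from $\sigma$ at four sites at most. Its weight is thus comparable to that of $\sigma$, and it determines $\sigma$ up to $L^C$ choices. The Cauchy--Schwarz inequality concludes.
\end{proof}

In a totally ordered set, we call \emph{arc} an interval or the complement of an interval.

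\begin{lmm}\label{path}
Let $\sigma,\xi\in\XX$ agree outside a totally ordered set $B\subset\Lambda$. Then
\[
\bigl(f(\sigma)-f(\xi)\bigr)^2\le N^4\sum_{A\text{ arc of }B:\ \sigma^A\in\XX}|\nabla f|^2(\sigma^A).
\]
\end{lmm}

\begin{proof}
It suffices to go from $\sigma$ to $\xi$ in at most $N^2$ steps of the kind counted in $\nabla$, through configurations $\sigma^A\in\XX$ with $A$ an arc. For Glauber dynamics, use the initial segments.

For Kawasaki dynamics, let $y_1<\dots<y_n$ be the sites where $\sigma\ne\xi$. The function $g(i)=\sigma_{y_1}+\dots+\sigma_{y_i}$ has $g(n)=0$, so it is defined on the cycle $\mathbb Z/n\mathbb Z$, where it has increments $\pm1$. Let $a$ be a minimum point and $a'$ a maximum point of $g$. They cut the cycle into two paths $I$ and $I'$ from $a$ to $a'$.

Consider the graph whose vertices are the pairs $(i,i')\in I\times I'$ with $g(i)=g(i')$. Two pairs are adjacent when both coordinates are neighbours along their paths. Let $p_i$ and $q_i$ be the numbers of higher and lower neighbours of $i$ in its path. The degree of $(i,i')$ is $p_ip_{i'}+q_iq_{i'}$.
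\begin{itemize}
\item If both coordinates are interior points, then $p\equiv q$ modulo $2$ for each of them, and the degree is even.
\item If exactly one is an endpoint, the other is an interior point of extreme height. It has $(p,q)=(2,0)$ or $(0,2)$, and the degree is even.
\item The remaining vertices are $(a,a)$ and $(a',a')$, of degree one.
\end{itemize}
Hence a simple path, of length at most $n^2$, joins $(a,a)$ to $(a',a')$.

At the vertex $(i,i')$, exchange the sites $y_j$ on the part of the cycle that lies between $i'$ and $i$ and passes through $a$. They form the trace of an arc, and the sum of $\sigma$ over them is zero, so the hybrid belongs to $\XX$. This set of sites is empty at $(a,a)$, is everything at $(a',a')$, and changes by two sites at each step.
\end{proof}

A \emph{layer} is a set $\{x\in\Lambda:x_1=a\}$, and a \emph{slab} is a union of consecutive layers. Let $\Pi_B$ be the conditional expectation under $\pi$ given the spins outside $B$.

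\begin{lmm}\label{slab}
(a) If $B$ is a union of $j$ layers, then $\|f-\Pi_Bf\|^2\le L^Ce^{CjL^{d-2}}\DD(f)$.

(b) Let $0\le m'<m^*$ and let $B$ be a union of at most three slabs. If $M$ has the parity of $|B|$ and $|M|\le m'|B|$, then
\[
\mu\Bigl(\sum_{x\in B}\sigma_x=M\Bigm|\text{spins outside }B\Bigr)\ge e^{-CS}.
\]
\end{lmm}

\begin{proof}
Order $B$ lexicographically, comparing the coordinate $x_2$ first. An edge inside $B$ that leaves an arc has an endpoint in one of two hyperplanes $\{x_2=\text{const}\}$. There are at most $4djL^{d-2}$ such edges.

(a) Write the conditional variance as half the mean of $(f(\sigma)-f(\xi))^2$ over two conditionally independent samples. Apply Lemma~\ref{path} and \eqref{cut}. There are at most $2N^2$ arcs, and for each of them $(\sigma,\xi)\mapsto(\sigma^A,\xi^A)$ is injective. The conditional variance is therefore at most $2N^6e^{16\beta djL^{d-2}}\,\Pi_B(|\nabla f|^2)$. Take the mean and use Lemma~\ref{grad}.

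(b) Under plus boundary conditions around $B$, every spin has mean at least $m^*$. The event $\{\sum_B\sigma\ge m'|B|\}$ then has probability at least $m^*-m'$. Changing the boundary condition costs at most $e^{CS}$, so this event has conditional probability at least $e^{-CS}$. The same holds for $\{\sum_B\xi\le-m'|B|\}$. For such a pair $(\sigma,\xi)$, some initial segment $A$ gives $\sum_B\sigma^A=M$. By \eqref{cut}, the product of the two probabilities is at most $(N+1)e^{CS}$ times the one we want to bound.
\end{proof}

\subsection{The killed process}

Our local equilibria will cover all but a very small part of $\XX$. The next proposition shows that what is left contains no deep trap. It bounds from below the exit rate of the process killed at rate one in a set $G$.

\begin{prp}\label{killed}
For every $\eps>0$ there is $K$ such that, whenever $\pi(\XX\setminus G)\le e^{-KS}$,
\[
\|f\|^2\le e^{\eps S}\bigl(\DD(f)+\pi(f^2\one_G)\bigr)\qquad\text{for all }f .
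\]
\end{prp}

\begin{proof}
For Kawasaki dynamics fix $m'\in(|m|,m^*)$ and an integer $q\ge4/(m'-|m|)$. For Glauber dynamics take $q=1$. Let $n>q$ be a large constant, and cut $\Lambda$ into slabs $T_1,\dots,T_n$ of $\lfloor L/n\rfloor$ or $\lceil L/n\rceil$ layers. With indices modulo $n$, put
\[
Z_i=T_i\cup\dots\cup T_{i+q-1},\qquad B_{ij}=Z_i\cup T_j .
\]
By Lemma~\ref{slab}(a) we can fix $n$ so that $\|f-\Pi_{B_{ij}}f\|^2\le e^{\eps S/3}\DD(f)$ for all $i,j$.

For Kawasaki dynamics, call $i$ \emph{good} for $(\sigma,j)$ if $|\sum_{B_{ij}}\sigma|\le m'|B_{ij}|$. A good index always exists. Indeed, the sums $\sum_{Z_i}\sigma$ have average $qM_L/n$, and consecutive ones differ by at most $2\lceil L/n\rceil S$. For some $i$ we thus have
\[
\Bigl|\sum_{B_{ij}}\sigma\Bigr|\le q|M_L|/n+3\lceil L/n\rceil S\le\bigl(|m|+3/q+o(1)\bigr)|B_{ij}|.
\]
For Glauber dynamics, call every index good.

View $\Pi_B$ as a Markov kernel and define
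\[
\Pi_j=\frac1n\sum_i\Pi_{B_{ij}},\qquad
\Pi_j'(\sigma,\cdot)=\frac1n\sum_{i\text{ good for }(\sigma,j)}\Pi_{B_{ij}}(\sigma,\cdot),
\]
\[
\Pi=\Pi_1\cdots\Pi_n,\qquad \Pi'=\Pi_1'\cdots\Pi_n' .
\]
Let $\mu^0_T$ be the free Ising measure on a slab $T$. If $i$ is good, Lemma~\ref{slab}(b) bounds $\Pi_{B_{ij}}(\sigma,\cdot)$ by $e^{CS}$ times the conditional law of $\mu$ given $\sigma$ outside $B_{ij}$. That law is at most $e^{CS}$ times the kernel which resamples each slab $T\subset B_{ij}$ independently from $\mu^0_T$. (Constants may now depend on $n$.) Composing these last kernels for $j=1,\dots,n$ resamples every slab, and so gives $\bigotimes_T\mu^0_T\le e^{CS}\mu$. Hence there is $K_0$ such that
\[
\Pi'(\sigma,\zeta)\le e^{K_0S}\pi(\zeta)\qquad(\sigma,\zeta\in\XX).
\]
The kernel $\Pi-\Pi'$ is nonnegative, has row sums at most $1-n^{-n}$, and satisfies $\pi(\Pi-\Pi')\le\pi$. Its norm on $\ell^2(\pi)$ is therefore at most $1-a$, where $a=1-(1-n^{-n})^{1/2}>0$.

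Take $K=K_0+1$, and let $g$ vanish on $G$. Then $\pi(|g|)^2\le e^{-KS}\|g\|^2$, so that
\[
\langle g,\Pi g\rangle\le(1-a+e^{-S})\|g\|^2\le(1-a/2)\|g\|^2 .
\]
It follows that $\frac a2\|g\|\le\|g-\Pi g\|\le\sum_j\|g-\Pi_jg\|$, and hence $\|g\|^2\le e^{\eps S/2}\DD(g)$. Apply this to $g=f\one_{\XX\setminus G}$. For a move from $\sigma\notin G$ to $\sigma'\in G$ we have $f(\sigma)^2\le2(f(\sigma)-f(\sigma'))^2+2f(\sigma')^2$. Therefore $\DD(g)\le2\DD(f)+CN\pi(f^2\one_G)$, and the result follows.
\end{proof}

\subsection{Soft capacities}

For $\kappa>0$ and possibly overlapping sets $\RR,\RR'\subset\XX$, the soft capacity of \cite{BG,BGM} is
\[
C_\kappa^\kappa(\RR,\RR')=\min_g\Bigl\{\DD(g)+\kappa\,\pi\bigl((g-1)^2\one_\RR\bigr)+\kappa\,\pi\bigl(g^2\one_{\RR'}\bigr)\Bigr\}.
\]
The first inequality below is the central step in the Poincaré inequality of \cite{BGM}.

\begin{lmm}\label{soft}
Suppose that $\kappa\,\pi(\RR)\var_{\pi_\RR}(f)\le\DD(f)$ for all $f$, and that the same holds for $\RR'$. Then
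\[
\bigl(\pi_\RR(f)-\pi_{\RR'}(f)\bigr)^2\le\frac{3\,\DD(f)}{C_\kappa^\kappa(\RR,\RR')}\le\frac{6\,\DD(f)}{\kappa\,\pi(\RR\cap\RR')} .
\]
\end{lmm}

\begin{proof}
For the first inequality use the test function $g=(f-\pi_{\RR'}(f))/(\pi_\RR(f)-\pi_{\RR'}(f))$. For the second, note that $(g-1)^2+g^2\ge1/2$ on $\RR\cap\RR'$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof1}

We write $\BB(u,r)$ for the set of $\sigma\in\{-1,1\}^\Lambda$ with $\rho(u_\sigma,u)<r$. Distances in $\mathbb Z^d$ are taken in the supremum norm.

\subsection{Exchange estimates}

Let $\sigma$ and $\xi$ be independent with law $\mu$, and put $t=(\sigma-\xi)/2$. Given them, open each edge $xy$ with $t_xt_y=1$ independently with probability $1-e^{-4\beta}$. Let $\omega$ be the set of open edges and $\nu$ the law of $(\sigma,\xi,\omega)$. Isolated sites count as clusters of $\omega$.

Consider an edge with $t_xt_y\neq0$. Its weight in $\nu$ is $e^{-2\beta}$ if it is closed, whatever the sign of $t_xt_y$, and $e^{-2\beta}(e^{4\beta}-1)$ if it is open. All the other factors depend only on $\sigma+\xi$. Thus, for some function $Y$,
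\[
\nu(\sigma,\xi,\omega)=Y(\sigma+\xi)\,(e^{4\beta}-1)^{|\omega|}\,\one\{t_xt_y=1\text{ for all }xy\in\omega\}.
\]
In particular $\nu$ is invariant under exchanging $\sigma$ and $\xi$ on a cluster. More generally, if $\omega'\subset\omega$ and no edge of $\omega'$ leaves $A$, then
\begin{equation}\label{swap}
\nu(\sigma,\xi,\omega)\le e^{4\beta|\omega\setminus\omega'|}\,\nu(\sigma^A,\xi^A,\omega').
\end{equation}

Given an integer $R$, let $g_x$ be the indicator that $\omega$ joins $x$ to a site at distance $R$ from $x$. The next lemma says that long clusters are rare when the two replicas show the same phases.

\begin{lmm}\label{short}
Let $u$ be $\pm1$-valued and let $\eta>0$. There are $R$ and $r_0,c>0$ such that
\[
\nu\Bigl(\sigma,\xi\in\BB(u,r_0)\ \text{ and }\ \sum_xg_x>\eta N\Bigr)\le e^{-cN}.
\]
\end{lmm}

\begin{proof}
\emph{Choice of $R$.} Make the same construction in a box $U$ with plus boundary conditions for both replicas. By the exchange symmetry, the probability that $0$ and $y\neq0$ are connected equals the mean of $t_0t_y$. This is half the covariance of $\sigma_0$ and $\sigma_y$. Let $U\uparrow\mathbb Z^d$ and use \eqref{dgr}. The mean $\theta_R$ of $g_0$ for two independent plus states is then at most $CR^{d-1}e^{-cR}$. Fix $R$ with $\theta_R\le\eta/10$, and put $\Delta=\{-R,\dots,R\}^d$ and $j=|\Delta|$.

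\emph{One cube.} Let $U$ be a cube of side $\ell$ and $U^\circ=\{x:x+\Delta\subset U\}$. For $s=\pm1$ put
\[
X_U^s=\sum_{x\in U^\circ}g_x+\frac j2\sum_{y\in U}\bigl(s(\sigma_y+\xi_y)-2m^*\bigr).
\]
Give the two replicas arbitrary boundary conditions around $U$, and write $\mathbb E$ for the corresponding mean. Write $\mathbb E^+_U$ when both boundary conditions are plus. Couple each replica monotonically with its plus version. The coupled spins differ at $y$ with probability half the difference of their means. The conditional mean of $g_x$ given the spins lies in $[0,1]$ and depends only on $x+\Delta$. Hence, for $x\in U^\circ$,
\[
\mathbb E g_x\le\mathbb E_U^+g_x+\frac12\sum_{y\in x+\Delta}\bigl(2\mathbb E_U^+\sigma_y-\mathbb E(\sigma_y+\xi_y)\bigr).
\]
The terms of the last sum are nonnegative, and each $y$ occurs for at most $j$ values of $x$. Summing over $x$ gives
\[
\mathbb EX_U^{+1}\le\sum_{x\in U^\circ}\mathbb E_U^+g_x+j\sum_{y\in U}\bigl(\mathbb E_U^+\sigma_y-m^*\bigr)=\bigl(\theta_R+o(1)\bigr)|U|\qquad(\ell\to\infty).
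\]
Flipping both replicas gives the same bound for $X_U^{-1}$. For large $\ell$, both means are thus at most $\eta|U|/5$, uniformly in the boundary conditions.

\emph{Concentration.} Fill $\Lambda$ with such cubes, separated from each other and from the complement of $\Lambda$ by corridors of width one. Fix $\ell$ so large that, in addition, the sets $U^\circ$ cover all but $\eta N/(10j)$ sites. Choose a $\pm1$-valued function $\tilde u$, constant on each box of a partition of $Q$ into $n$ boxes, with $\|u-\tilde u\|_1\le\eta/(20j)$. Let $s_U$ be the value of $\tilde u$ at a point of $U/L$. Given the spins outside the cubes, the variables $X_U^{s_U}$ are independent and bounded. By Hoeffding's inequality,
\[
\nu\Bigl(\sum_UX_U^{s_U}>2\eta N/5\Bigr)\le e^{-cN}.
\]
Take $r_0=\eta/(40jn)$. If $\sigma\in\BB(u,r_0)$, then
\[
\frac1N\sum_U\sum_{y\in U}s_U\sigma_y\ge m^*-\|u-\tilde u\|_1-nr_0-\frac\eta{10j}-o(1)\ge m^*-\frac\eta{5j},
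\]
and likewise for $\xi$. When both replicas are in $\BB(u,r_0)$ we therefore have
\[
\sum_xg_x\le\sum_UX_U^{s_U}+\eta N/5+\eta N/10 ,
\]
which proves the lemma.
\end{proof}

We can now improve the factor $e^{CS}$ in \eqref{cut} to $e^{\eps S}$.

\begin{prp}\label{exchange}
Let $u$ be $\pm1$-valued and let $\eps,r_1>0$. There are $r\in(0,r_1)$ and $c>0$, a set $\GG$ of triples $(\sigma,\xi,\omega)$, and a total order on $\Lambda$ attached to each triple in $\GG$, with the following properties.
\begin{itemize}
\item[i.] $\nu\bigl(\sigma,\xi\in\BB(u,r),\ (\sigma,\xi,\omega)\notin\GG\bigr)\le e^{-cN}$.
\item[ii.] If $(\sigma,\xi,\omega)\in\GG$ and $\sigma,\xi\in\BB(u,r)$, then $\sigma^A,\xi^A\in\BB(u,r_1)$ for every arc $A$ of the attached order.
\item[iii.] For every nonnegative function $\Psi$,
\[
\sum_{(\sigma,\xi,\omega)\in\GG}\nu(\sigma,\xi,\omega)\sum_{A\text{ arc}}\Psi(\sigma^A,\xi^A)\le e^{\eps S}\sum_{\zeta,\zeta'}\mu(\zeta)\mu(\zeta')\Psi(\zeta,\zeta').
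\]
\end{itemize}
\end{prp}

\begin{proof}
We shall choose $\delta\in(0,m^*r_1/12)$ small, and then $\eta$ small. Take $R$ and $r_0$ from Lemma~\ref{short}, and put $r=\min(r_0,r_1/6)$ and $\GG=\{\sum_xg_x\le\eta N\}$. This gives property i.

\emph{The order.} Let $h=\lceil\delta L\rceil$. For $0\le a<h$, let $\EE_a$ be the set of edges $\{x,x+e_i\}$, in any direction $i$, with $x_i\equiv a$ modulo $h$. These sets partition the edges, and $|\EE_a|\le2dS/\delta$. Call an edge of $\omega$ \emph{long} if its cluster has diameter at least $2R$. All sites of such a cluster have $g_x=1$, so a triple in $\GG$ has at most $d\eta N$ long edges. Choose $a$ such that the set $\Xi$ of long edges in $\EE_a$ satisfies $|\Xi|\le d\eta S/\delta$.

The clusters of $\omega_1=\omega\setminus\Xi$ have diameter less than $h$. Use the lexicographic order that compares $x_1$ first. List the clusters of $\omega_1$ according to their smallest sites, and list the sites of each cluster lexicographically. The resulting order on $\Lambda$ depends only on $\omega_1$.

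\emph{Property ii.} An initial segment of this order differs from a set $\{x_1<\text{const}\}$ by at most $(h+1)S$ sites. So an arc differs from a slab, or from the complement of a slab, by at most $3\delta N$ sites. A slab cuts any box into at most three boxes. Both hybrids therefore have a profile at distance less than $3r+6\delta/m^*\le r_1$ from $u$.

\emph{Property iii.} Let $A$ be the interval with endpoints $x$ and $x'$, or its complement. Let $\Xi'$ be the set of edges of $\omega_1$ that leave $A$. Clusters are intervals of the order. Hence each edge of $\Xi'$ lies in the cluster of $x$ or of $x'$, and its endpoints are lexicographically on either side of that site. It thus has an endpoint in the layer of that site, within distance $h$ of it. So $\Xi'$ is contained in a set of at most $4d(2h+1)^{d-1}$ edges determined by $x$ and $x'$.

Put $\omega_2=\omega_1\setminus\Xi'$. By \eqref{swap},
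\[
\nu(\sigma,\xi,\omega)\le e^{C(\delta^{d-1}+\eta/\delta)S}\,\nu(\sigma^A,\xi^A,\omega_2).
\]
Suppose we are given $(\sigma^A,\xi^A,\omega_2)$, together with $a,\Xi,x,x',\Xi'$ and the type of the arc. We recover $\omega_1$, then the order, then $A$, and finally $(\sigma,\xi,\omega)$. The number of possible values of these additional data is at most
\[
L^C\exp\Bigl(C\bigl(\delta^{d-1}+\delta^{-1}\eta\ln(1/\eta)\bigr)S\Bigr).
\]
Choose $\delta$ and then $\eta$ so that the product of the two factors is at most $e^{\eps S}$. Summing over $\omega_2$ gives property iii.
\end{proof}

\subsection{Local equilibria}

A first consequence is the equilibrium estimate needed for Kawasaki dynamics.

\begin{lmm}\label{ldp}
Under $\pi$ the profile satisfies a large deviation principle with speed $S$ and rate function $J$. Moreover $\mu(\XX)\ge e^{-CS}$.
\end{lmm}

\begin{proof}
There is nothing to prove for Glauber dynamics. In the Kawasaki case it suffices to prove the large deviation bounds for $\mu(\cdot\cap\XX)$, with rate $F$ on $\{\int u=m/m^*\}$ and $\infty$ elsewhere. The upper bound follows from $(H)$, since $E$ is compact and $F$ is lower semicontinuous.

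For the lower bound, let $F(u)<\infty$, $\int u=m/m^*$ and $\eps>0$. For all small $r_1$, lower semicontinuity gives $\mu(\BB(u,r_1))\le e^{-(F(u)-\eps)S}$. Take $r$ from Proposition~\ref{exchange}. By the second part of $(H)$, each of the two sets
\[
\BB^\pm=\BB(u,r)\cap\Bigl\{\pm\Bigl(\sum_x\sigma_x-M_L\Bigr)>0\Bigr\}
\]
has $\mu$-probability at least $e^{-(F(u)+\eps)S}$. If $(\sigma,\xi,\omega)\in\GG$ with $\sigma\in\BB^+$ and $\xi\in\BB^-$, some initial segment $A$ gives $\sigma^A\in\XX$. Apply the proposition with $\Psi$ the indicator of $(\XX\cap\BB(u,r_1))\times\BB(u,r_1)$. We get
\[
e^{-2(F(u)+\eps)S}-e^{-cN}\le e^{\eps S}\,\mu\bigl(\XX\cap\BB(u,r_1)\bigr)\,e^{-(F(u)-\eps)S}.
\]
Thus $\mu(\XX\cap\BB(u,r_1))\ge e^{-(F(u)+5\eps)S}$, as required.
\end{proof}

\begin{prp}\label{local}
Let $J(u)<\infty$ and $\eps>0$. There are $r=r(u,\eps)>0$, $c>0$ and sets $\RR_u\subset\XX\cap\BB(u,r)$ such that
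\[
\pi\bigl(\BB(u,r)\setminus\RR_u\bigr)\le e^{-cN},\qquad\pi(\RR_u)\le e^{-(J(u)-\eps)S},
\]
and, for all $f$,
\[
\pi(\RR_u)\var_{\pi_{\RR_u}}(f)\le e^{\eps S}\DD(f).
\]
\end{prp}

\begin{proof}
Put $\eps'=\eps/4$, and choose $r_1$ with $\pi(\BB(u,r_1))\le e^{-(J(u)-\eps')S}$. Apply Proposition~\ref{exchange} with $\eps'$ and $r_1$. Let $\BB=\XX\cap\BB(u,r)$, so that $\pi(\BB)\ge e^{-(J(u)+\eps')S}$. Let $p(\sigma,\xi)$ be the conditional probability of $\GG$ given the two replicas, and define
\[
\RR_u=\bigl\{\sigma\in\BB:\pi_\BB\bigl(p(\sigma,\cdot)\bigr)\ge3/4\bigr\}.
\]
By property i and Markov's inequality, $\pi(\BB\setminus\RR_u)\le4e^{-cN}/(\mu(\XX)^2\pi(\BB))$. This gives the first claim with a smaller $c$. The second follows from the choice of $r_1$.

For the third, put
\[
e(\sigma)=\sum_\xi\pi_\BB(\xi)\,p(\sigma,\xi)\bigl(f(\sigma)-f(\xi)\bigr)^2 .
\]
If $\sigma_1,\sigma_2\in\RR_u$, the function $\min(p(\sigma_1,\cdot),p(\sigma_2,\cdot))$ has $\pi_\BB$-mean at least $1/2$. Comparing $f(\sigma_1)$ and $f(\sigma_2)$ with $f(\xi)$ under this weight gives $(f(\sigma_1)-f(\sigma_2))^2\le4e(\sigma_1)+4e(\sigma_2)$. Hence
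\[
\pi(\RR_u)\var_{\pi_{\RR_u}}(f)\le\frac4{\pi(\BB)\mu(\XX)^2}\sum_{\substack{(\sigma,\xi,\omega)\in\GG\\\sigma,\xi\in\BB}}\nu(\sigma,\xi,\omega)\bigl(f(\sigma)-f(\xi)\bigr)^2 .
\]
Apply Lemma~\ref{path} with the order attached to each triple. Then use properties ii and iii with
\[
\Psi(\zeta,\zeta')=|\nabla f|^2(\zeta)\,\one\{\zeta\in\XX,\ \zeta'\in\XX\cap\BB(u,r_1)\}.
\]
The right-hand side is at most
\[
4N^4e^{\eps'S}\,\frac{\pi(\BB(u,r_1))}{\pi(\BB)}\,\pi(|\nabla f|^2)\le4N^4e^{3\eps'S}\,\pi(|\nabla f|^2),
\]
and Lemma~\ref{grad} concludes.
\end{proof}

\subsection{Eigenvalue estimates}

\noindent{\it Proof of the upper bound on $\gamma_k$.}
Since $\gamma_k\le CN$, we may assume $\Gamma_k>0$. Let $0<\eps<s<\Gamma_k$. Choose $u_0,\dots,u_k$ successively, with $u_j$ minimizing $J$ up to $\eps$ in the set
\[
\bigl\{u:J(u)<\infty,\ \Phi(u,u_i)>J(u)+s\text{ for all }i<j\bigr\}.
\]
These sets decrease with $j$, and they are nonempty because $s<\Gamma_k$. Put $h_j=J(u_j)+s-\eps$. For $i<j$ we have $J(u_i)\le J(u_j)+\eps$, and so $\Phi(u_i,u_j)>\max(h_i,h_j)$. The components of $u_j$ in $\{J\le h_j\}$, for $0\le j\le k$, are therefore pairwise disjoint.

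In a compact metric space, a component has arbitrarily small neighbourhoods that are both open and closed. We can thus find disjoint compact sets $K_j\ni u_j$, with $K_j$ relatively open in $\{J\le h_j\}$. Choose $r>0$ so that their closed $2r$-neighbourhoods are disjoint, and so that the neighbourhood of $K_j$ meets $\{J\le h_j\}$ only in $K_j$. Let $f_j$ be the indicator of $\{\sigma:\rho(u_\sigma,K_j)<r\}$.

A move changes the profile by $O(1/N)$. A move that changes $f_j$ thus starts from a profile at distance between $r/2$ and $3r/2$ from $K_j$, and $J>h_j$ on this closed set. By Lemma~\ref{ldp},
\[
\DD(f_j)\le e^{-(h_j-o(1))S},\qquad\|f_j\|^2\ge e^{-(J(u_j)+o(1))S}.
\]
The $k+1$ supports are disjoint and no move joins two of them. The min-max principle gives $\gamma_k\le e^{-(s-\eps-o(1))S}$, which is the desired bound. Lemma~\ref{slab}(a) with $B=\Lambda$ gives $\gamma_1\ge e^{-CS}$, so it also follows that $\Gamma_k<\infty$. \qed

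\medskip\noindent{\it Proof of the lower bound on $\gamma_k$.}
Fix $\eps>0$. Attach to each $u$ with $J(u)<\infty$ the open ball $O_u\subset E$ of radius $r(u,\eps)$ and the set $\RR_u$ of Proposition~\ref{local}. Only finitely many of them, chosen independently of $L$, will be used.

Suppose first that $u$ and $u'$ lie in the same component $\mathcal C$ of $\{J\le h\}$. We claim that
\begin{equation}\label{chain}
\bigl(\pi_{\RR_u}(f)-\pi_{\RR_{u'}}(f)\bigr)^2\le e^{(h+3\eps)S}\DD(f).
\end{equation}
Since $\mathcal C$ is connected, there is a finite chain of balls centred in $\mathcal C$, going from $O_u$ to $O_{u'}$, in which consecutive balls share a point of $\mathcal C$. By Lemma~\ref{ldp} and Proposition~\ref{local}, consecutive sets $\RR$ overlap with probability at least $e^{-(h+\eps)S}$. Apply Lemma~\ref{soft} with $\kappa=e^{-\eps S}$ to each link, and add up. This proves \eqref{chain}.

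Take $K$ from Proposition~\ref{killed}. Cover the compact set $\{J\le K+1\}$ by balls $O_{u_1},\dots,O_{u_n}$, and put $G=\bigcup_i\RR_{u_i}$. Then
\[
\pi(\XX\setminus G)\le e^{-(K+1-o(1))S}+ne^{-cN}\le e^{-KS}.
\]
Choose $V$ that achieves the infimum in $\Gamma_k$ up to $\eps$. Let $f$ satisfy the at most $k$ linear conditions $\pi_{\RR_{u'}}(f)=0$, $u'\in V$. Each $u_i$ is joined to a point of $V$ within $\{J\le J(u_i)+\Gamma_k+2\eps\}$. By \eqref{chain} and Proposition~\ref{local},
\[
\pi(f^2\one_G)\le\sum_i\pi(\RR_{u_i})\Bigl(\var_{\pi_{\RR_{u_i}}}(f)+\pi_{\RR_{u_i}}(f)^2\Bigr)
\le n\bigl(e^{\eps S}+e^{(\Gamma_k+6\eps)S}\bigr)\DD(f).
\]
Proposition~\ref{killed} now gives $\|f\|^2\le e^{(\Gamma_k+8\eps)S}\DD(f)$ on a subspace of codimension at most $k$. Hence $\gamma_k\ge e^{-(\Gamma_k+8\eps)S}$. \qed

\section{Proof of Theorem~\ref{glauber}}\label{proof2}

From now on we identify a $\pm1$-valued profile $u$ with the set $A=\{u=1\}$. We use standard facts on sets of finite perimeter, for which we refer to \cite{Mag}. One of them is
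\begin{equation}\label{submod}
P(A\cup A')+P(A\cap A')\le P(A)+P(A').
\end{equation}
Convexity and symmetry of $\tau$ give $\tau(n)\ge\tau_0|n|_\infty\ge\tau_0|n|_2/\sqrt d$.

\medskip\noindent{\it The mountain pass.}
Put $W=\Phi(\emptyset,Q)$. For any $A'$, one of $\Phi(\emptyset,A')$ and $\Phi(Q,A')$ is at least $W$. Since $P(\emptyset)=P(Q)=0$, we get $\Gamma_1\ge W$. Conversely, let $\mathcal C\subset\{P\le h\}$ be connected and contain $\emptyset$ and $Q$. Its image under the continuous map $A'\mapsto A\cup A'$ joins $A$ to $Q$. By \eqref{submod} this image lies in $\{P\le P(A)+h\}$. So $\Phi(A,Q)\le P(A)+W$, and the choice $V=\{Q\}$ gives $\Gamma_1\le W$.

The family $\{z_1\le s\}$, $0\le s\le1$, shows that $W\le\tau_0$. Any connected family containing $\emptyset$ and $Q$ contains a set of volume $1/2$. Such a set has Euclidean perimeter at least one in the open cube \cite{Had}. This gives $W\ge\tau_0/\sqrt d$, and $W=\tau_0$ when $\tau\ge\tau_0$ on the unit sphere.

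\medskip\noindent{\it Low temperature.}
It remains to show that $P(A)\ge\tau_0$ when $|A|=1/2$ and $\beta$ is large.

Suppose first that $A$ differs from the half cube $\{z_1\le1/2\}$ by a volume at most $\eta$, where $\eta=\eta(d)$ is small. Let $a(s)$ be the area of $\{z_1=s\}\setminus A$, and let $y(s)=\int_0^sa$. For $s\in(1/8,1/4)$, the relative isoperimetric inequality shows that the region $\{z_1<s\}$ contributes at least $c_1\tau_0\,y(s)^{1-1/d}$ to $P(A)$, with $c_1=c_1(d)$. We cannot have $y'>c_1y^{1-1/d}$ almost everywhere on this interval, since that would force $y(1/4)\ge(c_1/(8d))^d>\eta$. So, for a set of values of $s$ of positive measure, this region contributes at least $\tau_0a(s)$.

In the same way there are $s'\in(3/4,7/8)$ for which $\{z_1>s'\}$ contributes at least $\tau_0a'(s')$, where $a'(s')$ is the area of $A\cap\{z_1=s'\}$. For almost all $s$ and $s'$, the region between them contributes at least $\tau_0(1-a(s)-a'(s'))$, because $\tau(n)\ge\tau_0|n_1|$. Adding the three terms gives $P(A)\ge\tau_0$.

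Now let $P_1$ be the perimeter associated with the norm $|n|_1$. The Efron--Stein inequality bounds $\var(u)=1$ by the sum over $i$ of the proportion of lines in direction $i$ on which $u$ is not constant. This sum is at most $P_1(A)$. If $P_1(A)=1$, equality in the Efron--Stein inequality makes $u$ a sum of functions of one coordinate each. Being $\pm1$-valued, $u$ then depends on a single coordinate and has a single jump, so $A$ is one of the $2d$ half cubes. By compactness and lower semicontinuity, there is $c_2=c_2(d)>0$ such that $P_1(A)\ge1+c_2$ whenever $A$ differs from every half cube by a volume at least $\eta$.

Finally, the Peierls bound on the contour forced by Dobrushin boundary conditions gives $\tau(n)\ge(2\beta-C_d)|n|_1$, while $\tau_0\le2\beta$. For such a set $A$ and large $\beta$ we get $P(A)\ge(2\beta-C_d)(1+c_2)\ge\tau_0$. \qed

\section{Proof of Theorem~\ref{kawasaki}}\label{proof3}

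Put $\alpha=1-1/d$ and $a_\tau=\frac d2|\WW|^{1/d}$. Suppose that a set $A$ in a box stays away from all the faces that do not contain a given corner. Reflect it in the $d$ faces through that corner and apply Wulff's inequality in $\mathbb R^d$. This gives, for the perimeter relative to the box,
\begin{equation}\label{corner}
P(A)\ge a_\tau|A|^\alpha .
\end{equation}
For $v$ small and $0\le s\le v$, let $D_s$ be the intersection of $Q$ with a dilate of $\WW$ centred at the origin, chosen so that $|D_s|=s$. It achieves equality in \eqref{corner}.

Let now $A$ be any set of finite perimeter in $Q$, or in one of the two halves $\{z_1\le1/2\}$ and $\{z_1>1/2\}$. In each direction, choose a hyperplane in the middle third of this box whose section of $A$ has area at most $6|A|$. These hyperplanes cut $A$ into $2^d$ pieces $A_j$, one for each corner. By \eqref{corner} and the subadditivity of $s\mapsto s^\alpha$,
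\begin{equation}\label{pieces}
a_\tau|A|^\alpha\le\sum_jP(A_j)\le P(A)+C|A|,
\end{equation}
with perimeters relative to the box.

\medskip\noindent{\it Proof of the lower bound.}
Let $\bar D_v$ be the mirror image of $D_v$ in the hyperplane $\{z_1=1/2\}$. A connected family of sets of volume $v$ that contains $D_v$ and $\bar D_v$ contains a set with volume $v/2$ in each half of $Q$. By \eqref{pieces} applied in the two halves, that set has perimeter at least $2^{1/d}a_\tau v^\alpha-Cv$. For any $A'$, one of $\Phi(D_v,A')$ and $\Phi(\bar D_v,A')$ is at least $\Phi(D_v,\bar D_v)$. Therefore
\[
\Gamma_1\ge\Phi(D_v,\bar D_v)-J(D_v)\ge(2^{1/d}-1)a_\tau v^\alpha-Cv .
\]

\medskip\noindent{\it Proof of the upper bound.}
Let $|A|=v$ and $P(A)<\infty$, and put $P'=\sum_jP(A_j)$ for the pieces in \eqref{pieces}. For $\lambda\in[0,1]$, contract each piece towards its own corner by the factor $\lambda$, and call the union $A^\lambda$. Then $A^1=A$, $|A^\lambda|=\lambda^dv$ and $P(A^\lambda)\le\lambda^{d-1}P'$.

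Consider the closed set of pairs $(\lambda,s)\in[0,1]\times[0,v]$ such that $|A^\lambda\cup D_s|=v$. For each $\lambda$ its fibre is a nonempty interval, so this set is connected. It contains $(1,0)$ and $(0,v)$. The sets $A^\lambda\cup D_s$ thus form a connected family of volume $v$ that joins $A$ to $D_v$.

Along this family $s-|A^\lambda\cap D_s|=(1-\lambda^d)v$. By \eqref{submod} and \eqref{corner},
\[
P(A^\lambda\cup D_s)\le\lambda^{d-1}P'+a_\tau s^\alpha-a_\tau|A^\lambda\cap D_s|^\alpha
\le\lambda^{d-1}P'+a_\tau(1-\lambda^d)^\alpha v^\alpha .
\]
We have $P'\ge a_\tau v^\alpha$, and $x^\alpha+(1-x)^\alpha\le2^{1/d}$ for $x=\lambda^d\in[0,1]$. The last expression is therefore at most
\[
P'+(2^{1/d}-1)a_\tau v^\alpha\le P(A)+(2^{1/d}-1)a_\tau v^\alpha+Cv .
\]
The choice $V=\{D_v\}$ gives $\Gamma_1\le(2^{1/d}-1)a_\tau v^\alpha+Cv$. \qed

\begin{thebibliography}{CGMS}
\bibitem[BG]{BG} A. Bianchi and A. Gaudillière. Metastable states, quasi-stationary distributions and soft measures. \emph{Stochastic Process. Appl.} 126, 2016.
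\bibitem[BGM]{BGM} A. Bianchi, A. Gaudillière and P. Milanesi. On soft capacities, quasi-stationary distributions and the pathwise approach to metastability. arXiv:1807.11233.
\bibitem[Bo05]{Bod05} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem[Bo06]{Bod06} T. Bodineau. Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields} 135, 2006.
\bibitem[BI]{BI} T. Bodineau and D. Ioffe. Stability of interfaces and stochastic dynamics in the regime of partial wetting. \emph{Ann. Henri Poincaré} 5, 2004.
\bibitem[CCM]{CCM} N. Cancrini, F. Cesi and F. Martinelli. The spectral gap for the Kawasaki dynamics at low temperature. \emph{J. Stat. Phys.} 95, 1999.
\bibitem[CP]{CP} R. Cerf and Á. Pisztora. Phase coexistence in Ising, Potts and percolation models. \emph{Ann. Inst. H. Poincaré Probab. Statist.} 37, 2001.
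\bibitem[CGMS]{CGMS} F. Cesi, G. Guadagni, F. Martinelli and R. H. Schonmann. On the two-dimensional stochastic Ising model in the phase coexistence region near the critical point. \emph{J. Stat. Phys.} 85, 1996.
\bibitem[CMR]{CMR} L. Chayes, J. Machta and O. Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
\bibitem[DGR]{DGR} H. Duminil-Copin, S. Goswami and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem[GMV]{GMV} A. Gaudillière, P. Milanesi and M. E. Vares. Asymptotic exponential law for the transition time to equilibrium of the metastable kinetic Ising model with vanishing magnetic field. \emph{J. Stat. Phys.} 179, 2020.
\bibitem[GS]{GS} R. Gheissari and A. Sinclair. Low-temperature Ising dynamics with random initializations. \emph{Ann. Appl. Probab.} 33, 2023.
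\bibitem[GPY]{GPY} J. E. Goodman, J. Pach and C. K. Yap. Mountain climbing, ladder moving, and the ring-width of a polygon. \emph{Amer. Math. Monthly} 96, 1989.
\bibitem[Ha]{Had} H. Hadwiger. Gitterperiodische Punktmengen und Isoperimetrie. \emph{Monatsh. Math.} 76, 1972.
\bibitem[HKS]{HKS} R. Holley, S. Kusuoka and D. Stroock. Asymptotics of the spectral gap with applications to the theory of simulated annealing. \emph{J. Funct. Anal.} 83, 1989.
\bibitem[JS]{JS} M. Jerrum and A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.} 18, 1989.
\bibitem[MR]{MR} N. Madras and D. Randall. Markov chain decomposition for convergence rate analysis. \emph{Ann. Appl. Probab.} 12, 2002.
\bibitem[Mag]{Mag} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem[Ma94]{Mar94} F. Martinelli. On the two-dimensional dynamical Ising model in the phase coexistence region. \emph{J. Stat. Phys.} 76, 1994.
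\bibitem[Ma99]{Mar99} F. Martinelli. Lectures on Glauber dynamics for discrete spin models. \emph{Lecture Notes in Math.} 1717, Springer, 1999.
\bibitem[Pi]{Pis} Á. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem[SS]{SS} R. H. Schonmann and S. B. Shlosman. Wulff droplets and the metastable relaxation of kinetic Ising models. \emph{Comm. Math. Phys.} 194, 1998.
\bibitem[Sh]{She} S. Sheffield. Random surfaces. \emph{Astérisque} 304, 2005.
\bibitem[Th]{Tho} L. E. Thomas. Bound on the mass gap for finite volume stochastic Ising models at low temperature. \emph{Comm. Math. Phys.} 126, 1989.
\end{thebibliography}

\end{document}
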